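\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Rep}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hY}{\widehat Y}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\hol}{\mathrm{hol}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\textbf{Zariski closures of families of opers}}
\author{Claude}
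\date{Autonomous unpublished manuscript}
\maketitle

\noindent Fix a connected complex semisimple group $G\subset \SL_n(\C)$ and a hyperbolic Riemann surface $Y=\hY-P$, where $\hY$ is compact and $P$ is finite, possibly empty. We allow $Y$ to be disconnected. In that case, each space attached to $Y$ below is the product of those attached to its components.

Let $\Op(Y)$ be the space of $G$--opers on $Y$ with regular singularities and prescribed exponents at $P$, see section \ref{opers}. The exponents are arbitrary. This is an affine space, whose dimension we call $N$. Holonomy gives a holomorphic map
\[
\hol\colon \Op(Y)\to\Rep
\]
to the variety of representations $\pi_1(Y)\to G$ whose peripheral elements have semisimple parts in the conjugacy classes dictated by the exponents. The \textbf{relative character variety} is $\X=\Rep/\!\!/G$. When $G=\SL_2(\C)$, opers are projective structures on $Y$, and if the exponents are those of the Fuchsian structure, the \textbf{Bers slice} of $Y$ is the image in $\X$ of an open subset of $\Op(Y)$.

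For $G=\SL_2(\C)$ and $Y$ closed, D. Dumas and R. Kent proved that a Bers slice lies in no algebraic subvariety of dimension $N$ \cite{DK1}, and they expected the same for punctured surfaces. They later showed that Bers slices of closed surfaces are Zariski dense \cite{DK2}. Density holds with no restriction on the group, the punctures, or the exponents:

\begin{theorem}\label{dense}
The image of any nonempty open subset of $\Op(Y)$ is Zariski dense in an irreducible component of $\X$ of dimension $2N$. In particular, this is true of the Bers slice of every surface of finite type.
\end{theorem}

This is the top-dimensional case of a theorem about all analytic families of opers. The \textbf{rank} of an irreducible subvariety of $\Rep$ is the generic rank of W. Goldman's $2$--form on it, see section \ref{char}.

\begin{theorem}\label{main}
Let $A\subset\Op(Y)$ be an irreducible locally analytic set of dimension $k$. Let $Z$ and $V$ be the Zariski closures of its images in $\Rep$ and $\X$. Then
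\begin{enumerate}
\item $\rank Z\geq 2k$;
\item $\dim V\geq 2k$, and if equality holds, then $A$ lies in a $k$--dimensional algebraic subvariety of $\Op(Y)$.
\end{enumerate}
\end{theorem}

Both bounds are sharp. Within a Bers slice, the first is attained for every $Y$ and every $k$. The second is attained by the opers pulled back from a surface finitely covered by $Y$. By analogy with J. Ax's theorem on the exponential function \cite{Ax}, one may hope for more when $A$ is far from algebraic.

\begin{question}
If the Zariski closure of $A$ in $\Op(Y)$ has dimension $m$, is $\dim V\geq k+m$?
\end{question}

\noindent Theorem \ref{main} gives this when $m\leq k+1$. We do not know the answer in general.

\bigskip
\noindent Theorem \ref{main} controls the way opers meet algebraic subvarieties. Write $\X^\circ\subset\X$ for the symplectic manifold described in section \ref{char}.

\begin{theorem}\label{coiso}
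Let $V\subset \X^\circ$ be an irreducible coisotropic algebraic subvariety of codimension $c$. The set of opers with character in $V$ is empty or has pure codimension $c$ in $\Op(Y)$.
\end{theorem}

\begin{theorem}\label{discrete}
The following sets are closed and discrete.
\begin{enumerate}
\item The set of opers on $Y=\partial M$ whose holonomy extends to $\pi_1(M)$, where $M$ is a compact oriented $3$--manifold.
\item The set of pairs in $\Op(Y)\times\Op(Y')$ with conjugate holonomy, where $Y$ and $Y'$ are complex structures of finite type inducing opposite orientations on the same surface.
\item The set of opers on $Y$ whose holonomy is conjugate into a given real form of $G$.
\end{enumerate}
\end{theorem}

Several cases of Theorem \ref{discrete} are known. For $\SL_2(\C)$, the first part is due to Dumas, who deduces from it that skinning maps are finite-to-one \cite{D1}. For the same group, the second is due to S. Baba for closed surfaces \cite{Baba}, and to S. Tan for a punctured surface and its mirror image \cite{Tan}. The third goes back to G. Faltings \cite{Faltings} and was conjectured in higher rank by P. Etingof, E. Frenkel, and D. Kazhdan \cite{EFK}. P. Dimakis and R. Wentworth prove it, together with transversality, for real $\SL_n$--opers on closed surfaces \cite{DW}. They also report a proof announced by Etingof, which we have not seen.

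\bigskip
\noindent Our strategy comes from \cite{DK2} and \cite{D1}: algebraic equations constrain the directions in which a family of opers can go to infinity, and an analytic set has too many such directions. Those papers rest on measured laminations and actions on trees, see also \cite{D2}. We work instead with the periods of the spectral curve of a direction. The main step is Theorem \ref{limit}, which bounds these periods in terms of $Z$ however singular or nonreduced the spectral curve may be. Properness of the holonomy map, the obstacle to allowing punctures in \cite{DK1}, is not used.

\section{The character variety}\label{char}

In this section and the next we take $Y$ connected, of genus $g$, and write $\pi=\pi_1(Y)$. In general, Goldman's form is summed over the components. We refer to \cite{G1,GHJW} for background.

Let $K\supset\C$ be an algebraically closed field and $\rho\colon\pi\to\GL_n(K)$ a representation. A cocycle $c\colon\pi\to\mathfrak{gl}_n(K)$ is \textbf{parabolic} if it is a coboundary on each peripheral subgroup. Goldman's form $\omega(c,c')$ is the cup product of two such cocycles in parabolic cohomology, with coefficients paired by the trace.

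We will use the following way of computing it. The pair $c,c'$ defines an affine action
\[
\gamma\cdot(a,a')=\big(\Ad_{\rho(\gamma)}a+c(\gamma),\ \Ad_{\rho(\gamma)}a'+c'(\gamma)\big)
\]
on $\mathfrak{gl}_n(K)^2$, whose linear part preserves $\langle(a,a'),(b,b')\rangle=\tr(ab'-a'b)$. The \textbf{area} of a closed polygon with vertices $\xi_i$ is $\frac12\sum\langle \xi_i,\xi_{i+1}\rangle$. It is invariant under the action and additive under subdivision. Decompose $\hY$ into cells, with $P$ among the vertices, and lift to the universal cover of $Y$ with its cusps adjoined. As peripheral subgroups have fixed points, we may label the vertices equivariantly by points of $\mathfrak{gl}_n(K)^2$. For any such labeling,
\begin{equation}\label{area}
\omega(c,c')=\sum_{\text{$2$--cells of }\hY}\text{area of the polygon labeling a lift of the cell}.
\end{equation}
Indeed, the differences of the labels along edges are cellular cocycles representing $c$ and $c'$, and the area of a triangle is their antisymmetrized cup product.

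Let $Z\subset\Rep$ be an irreducible subvariety. Only finitely many conjugacy classes in $G$ have a given semisimple part, and so the peripheral conjugacy classes are constant on a smooth dense Zariski-open set $Z^\circ\subset Z$. A tangent vector $\dot\rho$ to $Z^\circ$ gives a parabolic cocycle $\dot\rho\rho^{-1}$. This makes $\omega$ an algebraic $2$--form on $Z^\circ$, and $\rank Z$ is its maximal rank.

The open set $\X^\circ\subset\X$ consists of the characters of irreducible representations whose centralizer is the center of $G$ and whose peripheral elements are regular. It is smooth, $\omega$ descends to a symplectic form on it, and its dimension is
\begin{equation}\label{dimension}
2N=(2g-2+|P|)\dim G-|P|\,\ell ,
\end{equation}
where $\ell$ is the rank of $G$.

No component of $\X$ has larger dimension. To see this, note that each point of $\X$ comes from an irreducible representation into one of finitely many Levi subgroups $L$, with finitely many possible peripheral classes $C_p\subset L$. Let $z$ be the dimension of the center of $L$. The dimension of the resulting family of characters is at most that of parabolic cohomology with coefficients in the Lie algebra of $L$, namely
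\[
(2g-2)\dim L+2z+\sum_{p}\dim C_p\ \leq\ (2g-2+|P|)\dim L-|P|\,\ell+2z .
\]
This is at most $2N$, since $2g-2+|P|\geq1$ and $\dim G-\dim L\geq 2z$.

\section{Opers}\label{opers}

We describe opers by their normal form, see \cite{BD}. Write $Y=\HH/\pi$ and lift $\pi$ to $\SL_2(\R)$. Let $\iota\colon\SL_2(\C)\to G$ be a principal homomorphism, with associated triple $\mathsf e,\mathsf h,\mathsf f$. The centralizer of $\mathsf e$ in the Lie algebra has a basis $\mathsf p_1,\dots,\mathsf p_\ell$ with $[\mathsf h,\mathsf p_i]=2(d_i-1)\mathsf p_i$, where $d_i\geq2$ and $\sum(2d_i-1)=\dim G$.

Let $q=(q_1,\dots,q_\ell)$, where $q_i$ is a holomorphic $d_i$--differential on $Y$ with poles of order at most $d_i$ at $P$, regarded as an automorphic form on $\HH$. The \textbf{oper} $q$ is the equation
\begin{equation}\label{ode}
s'=\Phi_q\,s,\qquad \Phi_q(z)=\mathsf f+\sum q_i(z)\,\mathsf p_i ,
\end{equation}
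for $s\colon\HH\to\C^n$. To prescribe its \textbf{exponents} is to fix the coefficient of $(dw/w)^{d_i}$ in each $q_i$ at each puncture $w=0$. By Riemann--Roch, any choice gives an affine space $\Op(Y)$ over
\[
\Q=\bigoplus_i H^0\big(\hY,\,K_{\hY}^{d_i}((d_i-1)P)\big),
\]
and $\dim\Q$ is the number $N$ in (\ref{dimension}).

If $s$ solves (\ref{ode}) and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\pi$, then so does
\begin{equation}\label{auto}
(\gamma^{-1}s)(z)=\iota\begin{pmatrix}(cz+d)^{-1}&c\\0&cz+d\end{pmatrix}s(\gamma z).
\end{equation}
Identifying solutions with their values at a basepoint, we obtain $\hol(q)\colon\pi\to G$. The transport around a horocycle converges, as the horocycle moves out a cusp, to a limit determined by the exponents. So the conjugacy classes of the semisimple parts of peripheral elements are constant on $\Op(Y)$.

For $R>0$, put $R\cdot q=(R^{d_i}q_i)$. A sequence $q^j$ in $\Op(Y)$ has \textbf{direction} $\varphi\in\Q$ if $R_j^{-1}\cdot q^j\to\varphi$ for some $R_j\to\infty$. Replacing $s$ by $R_j^{-\mathsf h/2}s$ then turns (\ref{ode}) into
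\begin{equation}\label{wkb}
s'=R_j\Phi_j\,s,\qquad\text{where $\Phi_j\to\Phi_\varphi$ locally uniformly on $\HH$.}
\end{equation}
This substitution has polynomial size in $R_j$, and so it does not affect exponential rates of growth.

\section{Periods}

Let $\varphi\in\Q$. The eigenvalues $\lambda_1,\dots,\lambda_n$ of $\Phi_\varphi\,dz$ are multivalued $1$--forms on $Y$, whose graph is the \textbf{spectral curve}. Let $\Sigma=\Sigma_\varphi$ be the disjoint union of the compact normalizations of its components, each repeated according to its multiplicity. This is an $n$--sheeted branched cover of $\hY$, and the $\lambda_a$ are the branches of a single form $\lambda$ on $\Sigma$. The $m$th elementary symmetric function of the $\lambda_a$ has poles of order less than $m$ at $P$. Hence $\lambda$ is holomorphic, and in a coordinate $w$ centered at any point of $\hY$,
\begin{equation}\label{growth}
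|\lambda_a|=O(|w|^{1/n-1})\,|dw| .
\end{equation}

Let $W_\varphi\subset H^1(\Sigma,\QQ)$ be the smallest subspace whose real span contains $[\re\lambda]$. Viewing $[\re\lambda]$ as a map $H_1(\Sigma,\QQ)\to\R$, we have
\[
W_\varphi=\{\chi\circ[\re\lambda]\ :\ \chi\colon\R\to\QQ\text{ is $\QQ$--linear}\},
\]
and $\dim W_\varphi$ is the dimension of the $\QQ$--span of the periods of $\re\lambda$. Write $\rank W_\varphi$ for the rank of the cup product on $W_\varphi$.

\begin{proposition}\label{strata}
There is a countable family of real analytic submanifolds of $\Q$ with the following property. Each $\varphi\in\Q$ lies in a member $L$ such that $\dim_\R L\leq\dim W_\varphi$, and such that complex subspaces of tangent spaces to $L$ have complex dimension at most $\frac12\rank W_\varphi$.
\end{proposition}

\begin{proof}
By a theorem of B. Kostant \cite{Kostant}, $\mathsf f$ is the only nilpotent element of $\mathsf f+\sum\C\mathsf p_i$. The map taking $\varphi$ to the characteristic polynomial of $\Phi_\varphi$ is weighted homogeneous, and it is therefore finite.

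By generic smoothness and induction on dimension, $\Q$ is a finite union of smooth locally closed subvarieties on each of which this map is an immersion, the $\Sigma_\varphi$ form a smooth proper family, and the ramification over $P$ is constant. On the total space of such a family, $\lambda$ is a holomorphic $1$--form. Indeed, near a point over $P$ it is $\mu\,dw/w$, where $w$ is a power of a local coordinate $u$ and $\mu$ is a holomorphic function vanishing along $u=0$. Cover these subvarieties by countably many coordinate balls $S$. On each we have a holomorphic period map $\varphi\mapsto[\lambda]\in H^1(\Sigma,\C)$.

By Cartan's formula, the derivative of this map along a vector $v$ is represented by the restriction $\alpha_v$ to the fiber of the contraction of $d\lambda$ with a lift of $v$. This restriction is independent of the lift, and so it is holomorphic. Its branches are the derivatives of the $\lambda_a$ along $v$. Thus $v\mapsto\alpha_v$ is complex linear and injective. A holomorphic form is determined by the real parts of its periods, and so $\varphi\mapsto[\re\lambda]$ is a real analytic immersion of $S$.

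For each rational subspace $W$, the preimage of $W\otimes\R$ in $S$ is a real analytic set, and hence a countable union of submanifolds $L$. They have dimension at most $\dim W$. Since $\int\re\alpha_v\wedge\re\alpha_{iv}\neq0$ for $v\neq0$, a complex subspace tangent to $L$ maps to a subspace of $W\otimes\R$ on which the cup product is nondegenerate. Let $S$ and $W$ vary.
\end{proof}

\section{Splitting}

Fix a sequence $q^j$ with direction $\varphi$. For a nonzero meromorphic $1$--form $\eta$ on $\hY$, the matrix $\Phi_\varphi/\eta$ is locally conjugate by $\eta^{\mathsf h/2}$ to $\mathsf f+\sum(\varphi_i/\eta^{d_i})\mathsf p_i$. The latter can be made triangular over a finite extension of the function field of $\hY$. So there is a finite set $E\supset P$ away from which $\Phi_\varphi$ is holomorphically triangularizable on simply connected sets, and any two $\lambda_a$ are either identical or nowhere equal. Let $\HH^\circ$ be the preimage of $\hY-E$.

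On a simply connected set $U\subset\HH^\circ$, choose primitives $H_a$ of the $\lambda_a$, and call the functions $h_a=\re H_a$ the \textbf{heights}. We say that $U$ is \textbf{split} if the equations (\ref{wkb}) have fundamental matrices $\Psi_j$ with
\[
\Big\|\Big(\Psi_j\,\diag\big(\exp(-R_jh_a)\big)\Big)^{\pm1}\Big\|\leq\exp(o(R_j))
\]
uniformly on compact subsets of $U$. By (\ref{auto}), this property is $\pi$--invariant. The following is a version of Y. Sibuya's block diagonalization, see \cite{Wasow}.

\begin{proposition}\label{parallelogram}
Let $\Omega\subset\HH^\circ$ be a closed parallelogram in a holomorphic coordinate $\zeta$, with sides in the directions $\sigma$ and $\tau$. Suppose that whenever $\lambda_a\neq\lambda_b$, the derivative of $h_a-h_b$ in the direction $\tau$ vanishes nowhere on $\Omega$, and its derivative in the direction $\sigma$ vanishes nowhere on the two sides parallel to $\sigma$. Then $\Omega$ is split.
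\end{proposition}

\begin{proof}
Let $\Lambda=\diag(\lambda_a/d\zeta)$, and let $[\,\cdot\,]$ denote the part of a matrix lying in the blocks where $\lambda_a=\lambda_b$. Fix a small $\epsilon>0$. Triangularize, and conjugate by a constant diagonal matrix to shrink the entries above the diagonal. This gauge transformation is independent of $j$, and for large $j$ it brings (\ref{wkb}) to the form $s'=R(\Lambda+\Theta)s$, with $R=R_j$ and $\|\Theta\|\leq\epsilon$ on $\Omega$.

Suppose that $\lambda_a\neq\lambda_b$. From any point of $\Omega$, move parallel to $\tau$ so as to increase $h_a-h_b$, and on reaching a side, move along it so as to increase $h_a-h_b$. All such paths end at the same corner $\zeta_{ab}$, and the rate of increase along them is bounded below by some $\kappa>0$. So the operator
\[
(I_{ab}u)(\zeta)=R\int_{\zeta_{ab}}^{\zeta}\exp\Big(R\int_{\xi}^{\zeta}(\lambda_a-\lambda_b)\Big)u(\xi)\,d\xi
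\]
has norm at most $1/\kappa$ on the space of functions continuous on $\Omega$ and holomorphic inside. Let $I$ act entrywise by the $I_{ab}$ on matrices $X$ with $[X]=0$, and consider
\[
X\longmapsto I\big(\Theta(1+X)-(1+X)B\big),\qquad B=[\Theta(1+X)].
\]
For $\epsilon$ small, independently of $j$, this is a contraction of the ball $\|X\|\leq\frac12$. Its fixed point satisfies
\[
X'=R\big((\Lambda+\Theta)(1+X)-(1+X)(\Lambda+B)\big).
\]
Let $T$ be the block diagonal solution of $T'=RBT$ equal to $1$ at a corner. Then $(1+X)\,T\diag(\exp RH_a)$ is a fundamental matrix, and $\|T^{\pm1}\|\leq\exp(C\epsilon R)$, with $C$ depending only on $\Omega$ and $n$. Now let $\epsilon$ tend to zero sufficiently slowly as $j\to\infty$.
\end{proof}

\begin{proposition}\label{triangulation}
Every point of $\HH^\circ$ has a split neighborhood. Moreover, $\hY$ has a triangulation, with $E$ among its vertices, such that the lifts of $\Delta-E$ are split for every closed triangle $\Delta$.
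\end{proposition}

\begin{proof}
For the first claim, take a small parallelogram with sides in generic directions.

Let $w$ be a coordinate centered at a point of $E$, and put $\zeta=\log w$. Each nonzero difference has a Puiseux expansion
\[
\lambda_a-\lambda_b=c_{ab}\exp(\nu_{ab}\zeta)(1+o(1))\,d\zeta\qquad\text{as }\re\zeta\to-\infty,
\]
with $c_{ab}\neq0$ and $\nu_{ab}>0$. Given an angle $\theta_0$, choose a nonreal $\tau$ so that all of the numbers $\re(\tau c_{ab}\exp(i\nu_{ab}\theta))$ are nonzero for $\theta$ in an interval about $\theta_0$. In this interval choose nearby angles $\theta_1<\theta_0<\theta_2$ at which all of the numbers $\re(c_{ab}\exp(i\nu_{ab}\theta))$ are nonzero. Proposition \ref{parallelogram} applies to every parallelogram that has two sides on the lines $\operatorname{Im}\zeta=\theta_1,\theta_2$, has two sides parallel to $\tau$, and lies far enough to the left. By a diagonal argument, the whole sector $\{0<|w|\leq r,\ \theta_1\leq\arg w\leq\theta_2\}$ is split for some $r$.

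By compactness of the circle, each point of $E$ is the center of a small disk in which all sufficiently thin sectors are split. Triangulate the complement of these disks finely, and join the boundary vertices to the centers by radii.
\end{proof}

\section{Degenerating}

\begin{theorem}\label{limit}
Let $Z\subset\Rep$ be an irreducible closed subvariety, and let $V$ be the closure of its image in $\X$. If a sequence of opers with holonomy in $Z$ has direction $\varphi$, then
\[
\rank W_\varphi\leq\rank Z\qquad\text{and}\qquad\dim W_\varphi\leq\dim V.
\]
\end{theorem}

We first pass to a limit over a valued field. This construction is standard: see A. Parreau \cite{Parreau} and, for sequences of connections, L. Katzarkov, A. Noll, P. Pandit, and C. Simpson \cite{KNPS}.

Fix a nonprincipal ultrafilter. For a sequence $x=(x_j)$ of complex numbers with $|x_j|^{1/R_j}$ bounded, let $|x|$ be the ultralimit of $|x_j|^{1/R_j}$. Modulo those with $|x|=0$, these sequences form an algebraically closed nonarchimedean field, whose absolute value is trivial on the constants $\C$. It contains the elements $t^r=(\exp(-rR_j))$ for $r\in\R$. By I. Kaplansky's theorem \cite{Kaplansky}, it embeds isometrically, preserving $\C$ and the $t^r$, in a Hahn series field
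\[
K=\Bbbk((t^\R)),
\]
with $\Bbbk\supset\C$ algebraically closed. The field $K$ is algebraically closed and spherically complete. Let $\OO$ be its valuation ring and $\mm$ the maximal ideal.

By (\ref{wkb}) and Gronwall's inequality, transport along a fixed path has size $\exp(O(R_j))$. So the $\hol(q^j)$ define a point $\rho\in Z(K)$, and transport from the basepoint to $z\in\HH$ defines a matrix $T_z\in\GL_n(K)$. For $v\in K^n$, let $\|v\|_z$ be the maximum norm of $T_zv$. The matrix in (\ref{auto}) is independent of $j$, and so
\begin{equation}\label{equiv}
\|\rho(\gamma)v\|_{\gamma z}=\|v\|_z .
\end{equation}
If $U$ is split, the columns of the $\Psi_j$ give a basis $e_1,\dots,e_n$ of $K^n$ with
\begin{equation}\label{flat}
\Big\|\sum c_ae_a\Big\|_z=\max_a\,|c_a|\exp h_a(z)\qquad\text{for all }z\in U.
\end{equation}

The first inequality comes from reducing Goldman's form modulo $\mm$. For $\SL_2$, a related calculation of the Poisson bracket at a valuation is due to J. March\'e and C.-L. Simon \cite{MS}.

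\begin{proof}[Proof of the first inequality]
Lift the triangulation of Proposition \ref{triangulation}, and choose heights and a basis as in (\ref{flat}) for each triangle, equivariantly. By (\ref{growth}), the heights extend continuously to the vertices. To the corner of $\Delta$ at a vertex $x$, assign the \textbf{frame} $u(\Delta,x)\in\GL_n(K)$ with columns $t^{h_a(x)}e_a$.

Write $u\sim v$ if $u^{-1}v\in\GL_n(\OO)$. If $\Delta$ and $\Delta'$ share an edge ending at $x$, then
\begin{equation}\label{adjacent}
u(\Delta,x)\sim u(\Delta',x),
\end{equation}
for both frames are orthonormal for the limit of $\|\cdot\|_z$ as $z$ tends to $x$ along the edge.

Fix the frames on one lift of each triangle. The others are then determined by $\rho$, and (\ref{adjacent}) amounts to finitely many open conditions on $\rho$. Since $K$ is algebraically closed and nontrivially valued, the dense Zariski-open set $Z^\circ(K)$ is dense in $Z(K)$ in the metric topology. So we may perturb $\rho$ into $Z^\circ(K)$ while preserving (\ref{adjacent}). The rest of the proof uses only the frames.

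A $\QQ$--linear map $\chi\colon\R\to\QQ$ defines a derivation
\[
D_\chi\Big(\sum c_rt^r\Big)=\sum\chi(r)c_rt^r
\]
of $K$, which kills $\C$ and carries $\OO$ into $\mm$. As $Z^\circ$ is defined over $\C$, the vector $D_\chi\rho$ is tangent to it. We claim that
\begin{equation}\label{residue}
\omega(D_\chi\rho,D_{\chi'}\rho)\equiv\big(\chi\circ[\re\lambda]\big)\smile\big(\chi'\circ[\re\lambda]\big)\pmod{\mm}.
\end{equation}
This gives the inequality, since a minor that is nonzero modulo $\mm$ is nonzero.

Label a frame $u$ by $\xi(u)=\big((D_\chi u)u^{-1},(D_{\chi'}u)u^{-1}\big)$. Then
\[
\xi(uv)=\xi(u)+\Ad_u\xi(v),
\]
so the labels are equivariant for the affine action of section \ref{char}. It also follows that the triangle with frames $u,ug_1,ug_2$ has area $\frac12\langle\xi(g_1),\xi(g_2)\rangle$. Call a matrix $\diag(t^{x_a})$ a \textbf{dilation}. Its label is $(\diag\chi(x_a),\diag\chi'(x_a))$, while the label of an element of $\GL_n(\OO)$ has entries in $\mm$. Hence the following polygons have area in $\mm$:
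\begin{enumerate}
\item[(a)] a polygon whose frames are all equivalent;
\item[(b)] a quadrilateral $u_0,u_1,v_1,v_0$ in which $u_0\sim v_0$ and $u_1\sim v_1$, and both $u_0^{-1}u_1$ and $v_0^{-1}v_1$ are dilations.
\end{enumerate}
For (b), cut along the diagonal $u_1v_0$ and base the two triangles at $u_0$ and $v_1$.

Now shrink each triangle slightly, inserting a quadrilateral along each edge and a polygon about each vertex. The vertices of this cell decomposition are the corners of the triangulation, and so they carry frames. By (\ref{adjacent}), the new polygons and quadrilaterals are of types (a) and (b), except for the polygons containing punctures.

Consider one of these, with peripheral element $\gamma$. The frames about the corresponding cusp are $u_0\sim u_1\sim\dots\sim u_m=\rho(\gamma)u_0$. The eigenvalues of $\rho(\gamma)$ lie in $\C$, and so there is a frame $b$ with $b^{-1}\rho(\gamma)b\in\GL_n(\C)$. Then $\xi(b)$ is fixed by $\gamma$, and may serve as the label of the cusp. By the Smith normal form over $\OO$, there are frames $v\sim u_0$ and $v^*\sim b$ such that $v^{-1}v^*$ is a dilation. Join the corner $u_0$ to the puncture by a path of three edges, with frames $u_0,v,v^*,b$. The slit polygon lifts to a cell with frames
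\[
b,\ v^*,\ v,\ u_0,\ \dots,\ u_m,\ \rho(\gamma)v,\ \rho(\gamma)v^* .
\]
It subdivides into $(b,v^*,\rho(\gamma)v^*)$ and $(v,u_0,\dots,u_m,\rho(\gamma)v)$, which are of type (a), and $(v^*,v,\rho(\gamma)v,\rho(\gamma)v^*)$, which is of type (b).

So, modulo $\mm$, only the shrunken triangles contribute to (\ref{area}). If $x_a$ and $y_a$ are the integrals of $\re\lambda_a$ along the two edges leaving a vertex of $\Delta$, in positive order, then $\Delta$ contributes
\[
\frac12\sum_a\big(\chi(x_a)\chi'(y_a)-\chi'(x_a)\chi(y_a)\big).
\]
The pairs $(\Delta,a)$ are the triangles of a triangulation of $\Sigma$, and the sum of these terms is the cup product in (\ref{residue}).
\end{proof}

\begin{proof}[Proof of the second inequality]
Return to the unperturbed $\rho$. Let $F_0$ be the algebraic closure in $K$ of the field generated over $\C$ by the traces of $\rho$, and let $\Gamma=\log|F_0^\times|$. This is a $\QQ$--vector space. Elements of $F_0^\times$ with linearly independent images in $\Gamma$ are algebraically independent over $\C$, and so $\dim_\QQ\Gamma\leq\dim V$. We show that the periods of $\re\lambda$ lie in $\Gamma$, working on one component of $Y$ at a time.

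Let $F\subset K$ be maximal among the extensions of $F_0$ with the same value group and residue field. Then $F$ is algebraically closed. It is also spherically complete, since a nest of balls with no common point in $F$ would have one in $K$, and this point would generate a larger such extension \cite{Kaplansky}. So every finite-dimensional normed space over $F$ has an orthogonal basis, and orthogonal bases of subspaces can be extended \cite[\S2.4]{BGR}. Exterior powers inherit norms, for which the wedges of an orthogonal basis are orthogonal and have the product norms.

Pick $z_0\in\HH^\circ$ and a basis satisfying (\ref{flat}) near $z_0$. Let $\M\subset K^n$ be the $F$--span of the $\pi$--orbit of this basis. The $F$--algebra spanned by $\rho(\pi)$ is finitely generated, and by Newton's identities its elements have characteristic polynomials over $F$. A finitely generated algebraic algebra satisfying a polynomial identity is finite dimensional \cite[Ch.~6]{Herstein}. So $\M$ has finite dimension $l$ over $F$. Fix a generator of $\bigwedge_F^l\M$, and let $\delta(z)$ be the logarithm of its norm with respect to $\|\cdot\|_z$.

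Let $U$ be a split open disk with basis $e_a$. The coordinates of the vectors of $\M$ span a finite-dimensional $F$--subspace of $K$, which has an orthogonal basis $\kappa_b$. So $\M$ lies in the $F$--span of the vectors $\kappa_be_a$. These are orthogonal over $F$ at every $z\in U$, and the logarithms of their norms are the harmonic functions $g_{(a,b)}=h_a+\log|\kappa_b|$. If the $p_I$ are the Pl\"ucker coordinates of our generator, then
\begin{equation}\label{plucker}
\delta=\max_I\Big(\log|p_I|+\sum_{i\in I}g_i\Big)\qquad\text{on }U.
\end{equation}
Thus $\delta$ is subharmonic on $\HH^\circ$, and $|d\delta|\leq l\max|\lambda_a|$. By (\ref{equiv}), $\delta\circ\gamma-\delta$ is constant for each $\gamma\in\pi$. So $d\delta$ descends to $\hY-E$, and the Laplacian of $\delta$ is a nonnegative measure there. Test this measure against a cutoff function that vanishes within distance $\epsilon$ of $E$, equals $1$ beyond distance $2\epsilon$, and has gradient $O(1/\epsilon)$. Integrating by parts and using (\ref{growth}), we get $O(\epsilon^{1/n})$. Hence $\delta$ is harmonic.

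By the maximum principle, a single $I$ now attains the maximum in (\ref{plucker}) throughout $U$. Let $(m_i)_{i\in I}$ be the basis of $\M$ projecting to the coordinate vectors indexed by $I$. Up to sign, the remaining coordinates of $m_i$ are ratios $p_{I'}/p_I$, where $I'$ is obtained from $I$ by replacing $i$. The maximality of $I$ therefore gives
\[
\log\Big\|\sum c_im_i\Big\|_z=\max_{i\in I}\big(\log|c_i|+g_i(z)\big)\qquad\text{for }c_i\in F\text{ and }z\in U.
\]

Call a germ of a harmonic function on $\HH^\circ$ \textbf{attained} if it is the germ of $z\mapsto\log\|m\|_z$ for some nonzero $m\in\M$. By the last formula and the maximum principle, the attained germs at any point of $U$ are exactly those of the functions $g_i+r$ with $i\in I$ and $r\in\Gamma$. So attained germs remain attained under analytic continuation in $\HH^\circ$, and at each point there are only finitely many of them modulo $\Gamma$. By (\ref{equiv}), they are also permuted by $\pi$.

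By the choice of $\M$, every height $h_a$ at $z_0$ is attained. Take a loop in $\Sigma$ that avoids the preimage of $E$ and is based on the $a$th sheet over $z_0$, and let $r$ be the period of $\re\lambda$ along it. Continuing $h_a$ repeatedly about the loop, we find that $h_a+r,\ h_a+2r,\dots$ are all attained. Two of these agree modulo $\Gamma$, and so $r\in\Gamma$. Such loops generate $H_1(\Sigma)$.
\end{proof}

\section{Analytic sets at infinity}

Choose an origin to identify $\Op(Y)$ with $\Q$. For $A\subset\Q$, let $A^\infty$ be the set of directions of sequences in $A$. It is closed, and it contains $0$ if $A$ is nonempty.

\begin{proposition}\label{infinity}
Let $A\subset\Q$ be a closed irreducible analytic set of dimension $k\geq1$. Suppose that $A^\infty$ is covered by countably many real analytic submanifolds. Then one of them has a tangent space containing a complex $k$--plane. If they all have real dimension at most $2k$, then $A$ is algebraic.
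\end{proposition}

\begin{proof}
By Baire's theorem, one of the submanifolds $L$ contains a neighborhood in $A^\infty$ of some point $x\in A^\infty$. Let $T$ be the largest complex subspace of $T_xL$, let $S$ be a complex complement to $T$ in $\Q$, and suppose that $\dim T<k$. The Levi form of $\mathrm{dist}(\cdot,L)^2$ at $x$ is positive definite on $S$. So there are an $\epsilon>0$ and a closed ball $B$ about $x$ such that $A^\infty\cap B\subset L$ and
\[
u(y)=\mathrm{dist}(y,L)^2-\epsilon|y-x|^2
\]
is plurisubharmonic in $B$ along every translate of $S$.

Choose $R_j\to\infty$ and points $x_j\in R_j^{-1}\cdot A$ converging to $x$. The analytic set $(R_j^{-1}\cdot A)\cap(x_j+S)$ has positive dimension at $x_j$. By the maximum principle, it contains a point $y_j\in\partial B$ with $u(y_j)\geq u(x_j)$. A limit $y$ of the $y_j$ lies in $A^\infty\cap\partial B\subset L$, and so $u(y)<0$. But $u(y)\geq u(x)=0$. This proves the first claim.

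For the second, we may assume that $k<N$. Choose linear coordinates on the summands of $\Q$, and let $\Pi\colon\C^N\to\Q$ be the finite map raising each coordinate to the power given by its weight $d_i$. Then $A'=\Pi^{-1}(A)$ has pure dimension $k$, and its cone $C$ of directions for the ordinary scaling lies in $\Pi^{-1}(A^\infty)$. So $C$ has $\sigma$--finite $2k$--dimensional Hausdorff measure. Its intersections with the spheres about the origin are disjoint and similar to one another, and so they have $2k$--measure zero. The image of $C-\{0\}$ in $\C\mathbb P^{N-1}$ then has $2k$--measure zero, and it misses a generic projective subspace of codimension $k$, see \cite{Chirka}. In suitable linear coordinates $(x',x'')\in\C^k\times\C^{N-k}$, we therefore have $|x''|\leq c\,(1+|x'|)$ on $A'$. By a theorem of W. Rudin \cite{Rudin}, a closed analytic set of pure dimension $k$ satisfying such a bound is algebraic. Hence $A=\Pi(A')$ is algebraic.
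\end{proof}

\section{Slicing}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $k\geq1$. As $A$ is irreducible, so is $Z$, and $A$ lies in an irreducible component $A_1$ of the closed analytic set $\hol^{-1}(Z)$. Let $k_1\geq k$ be the dimension of $A_1$.

By Theorem \ref{limit} and Proposition \ref{strata}, the set $A_1^\infty$ is covered by countably many real analytic submanifolds of real dimension at most $\dim V$, whose complex tangent subspaces have dimension at most $\frac12\rank Z$. By Proposition \ref{infinity}, one of them is tangent to a complex $k_1$--plane. So $\rank Z\geq2k_1$ and $\dim V\geq2k_1$. If $\dim V=2k$, then $k_1=k$, and the same proposition shows that $A_1$ is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
By the identity theorem, the image of a nonempty open set has the same Zariski closure $V$ as the image of $\Op(Y)$. This closure is irreducible, and $\dim V\geq2N$ by Theorem \ref{main}. We saw in section \ref{char} that $\dim\X\leq2N$.
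\end{proof}

Much smaller sets are already dense. By Proposition \ref{strata}, almost every $\varphi\in\Q$ has $\dim W_\varphi\geq2N$. Given a sequence of opers with such a direction, apply Theorem \ref{limit} to a subsequence whose holonomies lie in one component of the Zariski closure of the holonomies of the sequence. We find that the characters of the sequence are Zariski dense in $V$. For $G=\SL_2(\C)$ and $N\geq 1$, it follows that almost every complex line through a given point of the Bers embedding meets the Bers slice in a set that is Zariski dense in $V$.

\section{Intersecting}

\begin{proof}[Proof of Theorem \ref{coiso}]
Let $A$ be an irreducible component of the set in question, and let $Z$ be the Zariski closure of $\hol(A)$. Since $\X^\circ$ is smooth, $\dim A\geq N-c$.

On the smooth locus of $V$, the form $\omega$ has rank $2N-2c$. So $\omega^{N-c+1}$ pulls back to zero on a resolution of $V$. A dense open subset of $Z^\circ$ maps to $V$, and this map lifts to the resolution after passing to a smooth variety dominating $Z^\circ$. Hence $\rank Z\leq2N-2c$, and Theorem \ref{main} gives $\dim A\leq N-c$.
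\end{proof}

For example, let $G=\SL_2(\C)$, with the Fuchsian exponents. The traces of the $N$ curves of a pants decomposition Poisson commute \cite{G2}, and they have independent differentials at the Fuchsian point. Fixing $N-k$ of them defines a coisotropic subvariety through that point on which $\omega$ has rank $2k$. It meets the Bers slice in a set of dimension $k$, and so the first bound in Theorem \ref{main} is attained.

\begin{proof}[Proof of Theorem \ref{discrete}]
In the second part, we work on the surface $Y\sqcup Y'$. Each of the first two sets is then $\hol^{-1}(\mathcal D)$ for a constructible set $\mathcal D\subset\Rep$. In the first, $\mathcal D$ is the image of the variety of representations of $\pi_1(M)$ together with a conjugating element for each boundary component. In the second, it is the image of a variety of pairs $(\rho,g)$ under $(\rho,g)\mapsto(\rho,g\rho g^{-1})$.

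Let $Z$ be an irreducible subvariety with a dense open subset in $\mathcal D$. By generic smoothness, the tangent vectors at a general point of $Z$ lift to the parameterizing variety. In the first case their cohomology classes extend over $M$, and so their cup products vanish on $\partial M$. In the second, the contributions of $Y$ and $Y'$ cancel, as the orientations are opposite. So $\rank Z=0$.

Suppose that $\hol^{-1}(\mathcal D)$ has an accumulation point in the space of opers. Then so does $\hol^{-1}(\mathcal D_1)$ for some locally closed subvariety $\mathcal D_1\subset\mathcal D$. Hence some irreducible component $A$ of $\hol^{-1}(\overline{\mathcal D_1})$ has positive dimension and meets $\hol^{-1}(\mathcal D_1)$. The Zariski closure of $\hol(A)$ has a dense open subset in $\mathcal D_1$, and so it has rank zero. This contradicts Theorem \ref{main}.

For the third part, let $\sigma$ be the antiholomorphic involution defining the real form. For an oper $q$ on $Y$, the matrix $\sigma(\Phi_q(\bar z))$ defines an oper $q^*$ on the mirror image of $Y$, with respect to the principal triple $\sigma(\mathsf e),\sigma(\mathsf h),\sigma(\mathsf f)$. Its holonomy is $\sigma\circ\hol(q)$, and its exponents do not depend on $q$. All principal triples are conjugate. So $q\mapsto(q,q^*)$ is a continuous injection carrying the third set into a set of the second kind.
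\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ax} J. Ax. On Schanuel's conjectures. \emph{Ann. of Math.} 93, 1971.

\bibitem{Baba} S. Baba. Bers' simultaneous uniformization and the intersection of Poincar\'e holonomy varieties. \emph{Geom. Funct. Anal.} 33, 2023.

\bibitem{BD} A. Beilinson and V. Drinfeld. Opers. arXiv:math/0501398.

\bibitem{BGR} S. Bosch, U. G\"untzer, and R. Remmert. \emph{Non-Archimedean analysis}. Springer, 1984.

\bibitem{Chirka} E. M. Chirka. \emph{Complex analytic sets}. Kluwer, 1989.

\bibitem{DW} P. Dimakis and R. A. Wentworth. Discreteness of real $\SL_n$-opers. arXiv:2610.07453.

\bibitem{D1} D. Dumas. Skinning maps are finite-to-one. \emph{Acta Math.} 215, 2015.

\bibitem{D2} D. Dumas. Holonomy limits of complex projective structures. \emph{Adv. Math.} 315, 2017.

\bibitem{DK1} D. Dumas and R. P. Kent IV. Slicing, skinning, and grafting. \emph{Amer. J. Math.} 131, 2009.

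\bibitem{DK2} D. Dumas and R. P. Kent IV. Bers slices are Zariski dense. \emph{J. Topol.} 2, 2009.

\bibitem{EFK} P. Etingof, E. Frenkel, and D. Kazhdan. Hecke operators and analytic Langlands correspondence for curves over local fields. \emph{Duke Math. J.} 172, 2023.

\bibitem{Faltings} G. Faltings. Real projective structures on Riemann surfaces. \emph{Compositio Math.} 48, 1983.

\bibitem{G1} W. M. Goldman. The symplectic nature of fundamental groups of surfaces. \emph{Adv. Math.} 54, 1984.

\bibitem{G2} W. M. Goldman. Invariant functions on Lie groups and Hamiltonian flows of surface group representations. \emph{Invent. Math.} 85, 1986.

\bibitem{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey, and A. Weinstein. Group systems, groupoids, and moduli spaces of parabolic bundles. \emph{Duke Math. J.} 89, 1997.

\bibitem{Herstein} I. N. Herstein. \emph{Noncommutative rings}. Math. Assoc. of America, 1968.

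\bibitem{Kaplansky} I. Kaplansky. Maximal fields with valuations. \emph{Duke Math. J.} 9, 1942.

\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson. Harmonic maps to buildings and singular perturbation theory. \emph{Comm. Math. Phys.} 336, 2015.

\bibitem{Kostant} B. Kostant. Lie group representations on polynomial rings. \emph{Amer. J. Math.} 85, 1963.

\bibitem{MS} J. March\'e and C.-L. Simon. Valuations on the character variety: Newton polytopes and residual Poisson bracket. arXiv:2104.04340.

\bibitem{Parreau} A. Parreau. Compactification d'espaces de repr\'esentations de groupes de type fini. \emph{Math. Z.} 272, 2012.

\bibitem{Rudin} W. Rudin. A geometric criterion for algebraic varieties. \emph{J. Math. Mech.} 17, 1968.

\bibitem{Tan} S. Tan. Finiteness of Fuchsian equations with unitarizable monodromy on compact Riemann surfaces. arXiv:2610.17116.

\bibitem{Wasow} W. Wasow. \emph{Asymptotic expansions for ordinary differential equations}. Interscience, 1965.

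\end{thebibliography}

\end{document}
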